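\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\newtheorem{COR}{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pp}{\mathbb P}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}

\title{Algebraically integrable bodies in odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A body is algebraically integrable if the volume cut from it by a hyperplane is an algebraic function of the hyperplane. We prove that in odd dimension the only such convex bodies with $C^1$ boundary are the ellipsoids. This settles the convex case of a problem of Arnold. For smooth bodies, convex or not, we show that algebraic integrability is equivalent to the vanishing of one homology class for each boundary component, and to the rationality of the Fantappi\`e transform. The proofs combine a local analysis at a general point of the discriminant with projective duality. We also exhibit an infinite family of non-convex examples.
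\end{abstract}

\maketitle

\section{Introduction}

Archimedes knew that the volume of a spherical segment is a polynomial in its height. Newton showed, in Lemma XXVIII of the \emph{Principia}, that nothing of this kind happens in the plane: the area cut from a smooth oval by a line never depends algebraically on the line.

In 1987 Arnold asked whether there are smooth bodies, other than the ellipsoids of odd dimension, which behave like the sphere of Archimedes \cite[Problems 1987-14, 1988-13, 1990-27]{Arnold}. The purpose of this paper is to answer the question for convex bodies, and to give a necessary and sufficient condition for all the others.

\subsection{Algebraically integrable bodies}
A body is a non-empty compact set $K\subset\R^n$ which is the closure of its interior. It is \emph{smooth} if its boundary is a $C^\infty$ hypersurface. For $\xi\in\R^n\setminus\{0\}$ and $t\in\R$ put
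\[
V_K(\xi,t)=\vol\{x\in K:\ \xi\cdot x\le t\},\qquad A_K=\partial_tV_K .
\]
The body is {\bf algebraically integrable} if $P(\xi,t,V_K(\xi,t))\equiv0$ for some non-zero polynomial $P$. We call $A_K$ the section function of $K$.

\subsection{Arnold's problem}
Vassiliev proved that no smooth body of even dimension is algebraically integrable \cite{V15}. Accordingly, \emph{throughout the paper $n=2k+1\ge3$ is odd}.

In odd dimension he found obstructions, coming from Picard--Lefschetz theory, which exclude the general body bounded by a hypersurface of degree at least three \cite[Chapter III]{V02}. He later discovered that thin tubes around round spheres of even dimension have finitely valued volume functions \cite{V20}. These tubes are not convex.

Ellipsoids have been characterized under stronger hypotheses. Koldobsky, Merkurjev and Yaskin \cite{KMY} did so for smooth convex bodies whose section function is a polynomial in $t$ on its support. Agranovsky \cite{Agr} treated algebraic section functions subject to a condition which forbids real singularities. We refer to \cite{survey} for a survey. As far as we know, the convex case of Arnold's problem has remained open.

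Our strategy resembles the one used by Mar\'{\i}n and Pereira \cite{MP} for webs on $\pp^2$. They decide the vanishing of a global covariant, the curvature, by examining it at a general point of the discriminant, and they control the discriminant by projective duality. Here $\partial_t^nA_K$ plays a role similar to that of the curvature. The steps are the following:
\begin{enumerate}
\item show that {\bf regularity along the discriminant} forces $\partial_t^nA_K$ to vanish;
\item turn this into a constraint on the {\bf Legendre transform} of $\partial K$;
\item show that for {\bf convex bodies} the Legendre transform has degree two.
\end{enumerate}

\subsection{Regularity along the discriminant}
Let $X\subset\pp^n$ be an irreducible complex hypersurface. Its Legendre transform is the dual variety $\check X\subset\check\pp^n$, the closure of the set of its tangent hyperplanes. Assume that $\check X$ is a hypersurface. It is then the main component of the discriminant of the family of hyperplane sections of $X$.

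Let $Z\to X$ be a resolution of singularities, chosen as in \S\ref{SS:sections}, and let $Z_H$ be the preimage of the hyperplane $H=\{\xi\cdot x=t\}$. When $H$ is close to a general point of $\check X$, the variety $Z_H$ contains a vanishing sphere $\delta$ of dimension $n-2$. Let $J(\xi,t)$ be the complex volume which $\delta$ bounds in $H$. For a small cap of a real convex hypersurface, $J$ is the section function.

\begin{THM}\label{T:1}
The following conditions are equivalent.
\begin{enumerate}[\rm(a)]
\item The germ $J$ is algebraic.
\item Every determination of $J$ is single-valued around a general point of $\check X$.
\item The class of $\delta$ in $H_{n-2}(Z_H,\Q)$ is zero.
\item $\partial_t^nJ=0$.
\end{enumerate}
\end{THM}

When these conditions hold we say that $X$ is {\bf Archimedean}.

\subsection{Smooth bodies and their Legendre transforms}
The Fantappi\`e transform of $K$ is the germ at $(\xi,s)=(0,1)$ of
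\[
\Phi_K(\xi,s)=\int_K\frac{dx}{(s-\xi\cdot x)^{n+1}} .
\]
It is well known to be rational when $K$ is a polytope. Our second result says that this property singles out the algebraically integrable bodies among the smooth ones.

\begin{THM}\label{T:2}
For a smooth body $K\subset\R^n$ the following conditions are equivalent.
\begin{enumerate}[\rm(a)]
\item $K$ is algebraically integrable.
\item Each connected component of $\partial K$ lies in an Archimedean hypersurface.
\item For almost every $\xi$, the function $A_K(\xi,\cdot)$ is piecewise polynomial, with finitely many pieces, all of degree less than $n$.
\item $\Phi_K$ is a rational function.
\end{enumerate}
\end{THM}

The poles of $\Phi_K$ tie the Legendre transform of $\partial K$ to its topology.

\begin{COR}\label{C:1}
Let $K$ be a smooth algebraically integrable body with connected boundary $M$, and let $X$ be the Zariski closure of $M$. For general $\xi\in\R^n$, every hyperplane $\{\xi\cdot x=t\}$, $t\in\C$, which belongs to $\check X$ is real and tangent to $M$, and all the critical points of $\xi\cdot x$ on $M$ have even index. Moreover
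\[
\deg\check X=\chi(M).
\]
In particular $K$ is an ellipsoid if $M$ is homeomorphic to a sphere, or if $n=3$.
\end{COR}

Theorem \ref{T:2} also produces examples. Some of them are listed in Table \ref{Table:1}. The second row consists of Vassiliev's tubes, and the rows after it appear to be new.

\begin{table}[ht]
\begin{tabular}{|l|c|c|}\hline
{\bf Body} & $n$ & $\deg\check X=\chi(M)$\\ \hline
ellipsoid & $2k+1$ & $2$\\ \hline
tube around $S^{2a}$, with $a,b\ge1$ & $2a+2b+1$ & $4$\\ \hline
tube around $\C\pp^2\subset\mathfrak u(3)$ & $9$ & $6$\\ \hline
tube around $\mathrm{Gr}(p,\C^r)\subset\mathfrak u(r)$, $r$ odd & $r^2$ & $2\binom rp$\\ \hline
tube around the flag manifold in $\mathfrak u(r)$, $r$ odd & $r^2$ & $2\cdot r!$\\ \hline
\end{tabular}
\medskip
\caption{Some smooth algebraically integrable bodies.}\label{Table:1}
\end{table}

\subsection{Convex bodies}
Corollary \ref{C:1} already answers Arnold's question for smooth convex bodies. A separate argument shows that almost no regularity is needed.

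\begin{THM}\label{T:3}
Let $K\subset\R^n$, with $n\ge3$ odd, be a convex algebraically integrable body. Assume that $\partial K$ is of class $C^1$, or that it contains a non-empty open piece of class $C^2$ with non-zero Gauss curvature. Then $K$ is an ellipsoid.
\end{THM}

Polytopes show that some hypothesis on $\partial K$ is necessary. A segment of a parabola shows that a curved piece is not an obstruction in the plane.

\subsection{Sources of the arguments}
The use of the Picard--Lefschetz formula in the implication (a)$\Rightarrow$(b) of Theorem \ref{T:1} is Vassiliev's \cite{V02}. The implication (c)$\Rightarrow$(d) is an analogue of Petrovsky's condition for lacunas \cite{ABG}. Stationary phase and the polynomiality of moments are the main tools of \cite{KMY,Agr}. The logarithmic singularities of Cauchy integrals of algebraic functions, which drive the proof of Theorem \ref{T:3}, were studied in \cite{PRY}.

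\section{Regularity along the discriminant}

In this section $X\subset\pp^n$ is an irreducible hypersurface whose dual is a hypersurface, with irreducible equation $Q(\xi,t)=0$. We use biduality freely: an irreducible projective variety is the dual of its dual. In particular a general $H\in\check X$ is tangent to $X$ at a single point $p$. This point is smooth and lies in $\C^n$, and the tangency is non-degenerate.

\subsection{Hyperplane sections}\label{SS:sections}
Fix a projective resolution $\nu:Z\to X$ such that the preimage $D$ of the hyperplane at infinity has simple normal crossings. We choose it to be an isomorphism over the smooth points of the normalization of $X\cap\C^n$. Write $Z_H=\nu^*H$ and $Z_H^\circ=Z_H\setminus D$. By a stratum we mean $Z$ itself, or a component of an intersection of components of $D$.

\begin{lemma}\label{L:node}
For general $H\in\check X$, the divisor $Z_H$ cuts every stratum smoothly, except for one ordinary double point of $Z_H$, lying over $p$.
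\end{lemma}

\begin{proof}
Let $S$ be a stratum. Consider the pairs $(z,H)\in S\times\check\pp^n$ such that the equation of $H$, pulled back to $S$, vanishes at $z$ together with its differential. Let $C$ be an irreducible component of this set, and let $Y\subset X$ be the image of $C$ under $(z,H)\mapsto\nu(z)$. By generic smoothness, for general $(z,H)\in C$ the hyperplane $H$ is tangent to $Y$ at $\nu(z)$. Hence the image of $C$ in $\check\pp^n$ lies in $\check Y$.

If this image contains $\check X$, then $\check Y=\check X$ and $Y=X$. In that case $S=Z$, and $C$ is birational to the conormal variety of $X$. So $C$ contributes only the non-degenerate tangency at $p$.
\end{proof}

Let $U\subset\C^{n+1}$ be the Zariski open set of those $(\xi,t)$ with $\xi_1\ne0$ for which $Z_H$ cuts all the strata smoothly. Over $U$ the pairs $(Z_H,Z_H\cap D)$ form a locally trivial family. Put
\[
\eta=\xi_1^{-1}x_2\,dx_3\wedge\dots\wedge dx_n,\qquad u=\xi\cdot x ,
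\]
so that $du\wedge d\eta=dx$. The form $\eta$ is holomorphic of top degree on $Z_H^\circ$, hence closed. Each class $\gamma\in H_{n-2}(Z_H^\circ,\Q)$ therefore defines a multivalued holomorphic function on $U$, the \emph{period}
\[
I_\gamma(\xi,t)=\int_\gamma\eta .
\]

\subsection{The vanishing period}\label{SS:J}
Near a general point, $\{Q=0\}$ is a graph $t=h(\xi)$, where $h(\xi)$ is the critical value of $u|_X$ near $p$. The Morse lemma with parameters gives coordinates $y=(y_1,\dots,y_{2k})$ on $X$ in which $u=h+\sum y_i^2$. Its proof by induction on the number of variables uses only implicit functions, divisions and square roots. So we can take these coordinates algebraic in $(x,\xi)$.

Extend the $y_i$ to a neighborhood of $p$ in $\C^n$ as functions independent of $x_1$. Then $dx=\rho(y)\,du\wedge dy$ with $\rho(0)\ne0$. Let $B\subset\R^{2k}$ be the unit ball. The vanishing sphere $\delta$ is the boundary of $\{u=t,\ y\in\sqrt{t-h}\,B\}$, and we define $J=I_\delta$. By Stokes' theorem, for a suitable orientation,
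\begin{equation}\label{E:J}
J(\xi,t)=(t-h)^k\int_B\rho\big(\sqrt{t-h}\,y\big)\,dy=\sum_{j\ge k}c_j(\xi)\,(t-h)^j .
\end{equation}
Only integer powers occur, because odd monomials integrate to zero. Thus $J$ is holomorphic across $\check X$, the $c_j$ are algebraic functions, and $c_k\neq0$.

Let $T$ be the monodromy along a small loop around $\{Q=0\}$ at the chosen point. By Lemma \ref{L:node} and the Picard--Lefschetz formula,
\begin{equation}\label{E:PL}
T\gamma=\gamma\pm\langle\gamma,\delta\rangle\,\delta ,
\end{equation}
both in $H_{n-2}(Z_H^\circ,\Q)$ and in $H_{n-2}(Z_H,\Q)$. Since $n-2$ is odd, $\langle\delta,\delta\rangle=0$.

\subsection{A lemma on periods}
The period $I_\gamma$ depends on the hyperplane at infinity. The next lemma shows that its $n$-th derivative sees only the compact variety $Z_H$.

\begin{lemma}\label{L:tube}
If the image of $\gamma\in H_{n-2}(Z_H^\circ,\Q)$ in $H_{n-2}(Z_H,\Q)$ is zero, then $\partial_t^nI_\gamma=0$.
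\end{lemma}

\begin{proof}
Fix $(\xi,t)\in U$. Transport $\gamma$ to the sections $\{u=s\}$ with $|s-t|=\varepsilon$, and let $\tau\gamma$ be the $(n-1)$-cycle swept out. By Cauchy's formula,
\[
\partial_t^nI_\gamma=\frac{n!}{2\pi i}\int_{\tau\gamma}\omega,\qquad\text{where}\quad\omega=\frac{du\wedge\eta}{(u-t)^{n+1}} .
\]
We have $d\omega=-dx/(u-t)^{n+1}$. Since $dx$ has a pole of order $n+1$ at infinity, $d\omega$ is holomorphic on $\pp^n\setminus H\simeq\C^n$. Let $\theta$ be a holomorphic primitive of $d\omega$ there.

The form $\omega-\theta$ is closed on $\C^n\setminus H\simeq\C^{n-1}\times\C^*$. It has degree $n-1\ge2$, so it is exact, and we may replace $\omega$ by $\theta$ in the integral. The pull-back of $\theta$ is holomorphic of top degree, hence closed, on the whole of $Z\setminus Z_H$. Finally, the class of $\tau\gamma$ in $Z\setminus Z_H$ is the image of $\gamma$ under Leray's tube map
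\[
H_{n-2}(Z_H,\Q)\longrightarrow H_{n-1}(Z\setminus Z_H,\Q),
\]
so it is zero.
\end{proof}

\subsection{Proof of Theorem \ref{T:1}}
The passage from local to global rests on Deligne's semisimplicity theorem \cite[Th\'eor\`eme 4.2.6]{Deligne}: \emph{for a smooth projective family over a smooth connected complex algebraic variety, the monodromy representation on the rational cohomology of a fiber is semisimple.}

The determinations of $J$ are the periods $I_{g\delta}$ with $g\in\pi_1(U)$. By (\ref{E:PL}), after $m$ turns around $\check X$ the period $I_{g\delta}$ becomes
\[
I_{g\delta}\pm m\langle g\delta,\delta\rangle J .
\]
As $J\ne0$, condition (b) means that $\langle g\delta,\delta\rangle=0$ for every $g$. If this fails then $J$ has infinitely many determinations. Hence (a) implies (b).

Assume (b). Let $W\subset H_{n-2}(Z_H,\Q)$ be the span of the classes $g\delta$, so that $\delta$ is orthogonal to $W$. By Deligne's theorem $W$ has an invariant complement $W'$. For $w\in W'$ we get
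\[
\pm\langle w,\delta\rangle\,\delta=Tw-w\in W\cap W'=0 .
\]
If $\delta$ were not zero, it would be orthogonal to $W'$ as well, against Poincar\'e duality. This proves (c).

Lemma \ref{L:tube} shows that (c) implies (d). If (d) holds then the sum in (\ref{E:J}) is finite, and $J$ is algebraic. \qed

\medskip

Since $\check X$ is irreducible, condition (c) does not depend on the general point of $\check X$ at which $\delta$ is taken.

\section{Smooth bodies and the Legendre transform}

We will use the following observation several times.

\begin{remark}\label{R:sa}
Let $f$ be a continuous real function on an open semialgebraic set, and suppose that $P(y,f(y))\equiv0$ for a non-zero polynomial $P$. We may take $P$ real and squarefree. Away from the zeros of its leading coefficient and of its discriminant in the last variable, $f$ follows one simple root of $P$ on each connected component. Hence $f$ is semialgebraic, and it is analytic outside a proper algebraic subset. If $f$ is $C^\infty$ then it is analytic everywhere \cite[Proposition 8.1.8]{BCR}.
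\end{remark}

\subsection{Real tangencies}
Let $K$ be a smooth body with boundary $M$. Call $\xi\in\R^n$ \emph{regular} if $u=\xi\cdot x$ is a Morse function on $M$ with distinct critical values. Almost every $\xi$ is regular. Indeed, $u$ is Morse for almost every $\xi$ by Sard's theorem, and the gradient in $\xi$ of a critical value is the corresponding critical point, so two critical values agree only along hypersurfaces.

\begin{lemma}\label{L:real}
Let $\xi$ be regular, and let $h$ be a critical value of index $m$. Near $t=h$ the distribution $\partial_t^kA_K(\xi,\cdot)$ is the sum of a continuous function and of a non-zero multiple of $\mathbf 1_{t>h}$ if $m$ is even, or of $\log|t-h|$ if $m$ is odd.
\end{lemma}

\begin{proof}
Let $\mathbf n$ be the outer normal of $M$. The Fourier transform of $A_K(\xi,\cdot)$ is
\[
\int_Ke^{-i\lambda u}dx=\frac{i}{\lambda|\xi|^2}\int_M(\xi\cdot\mathbf n)\,e^{-i\lambda u} .
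\]
By stationary phase in dimension $2k$, the Fourier transform of $\partial_t^kA_K$ is
\[
\sum_jb_j\,e^{-i\lambda h_j}\,\frac{(i\operatorname{sgn}\lambda)^{m_j}}{i\lambda}+O(\lambda^{-2}),\qquad|\lambda|\to\infty .
\]
Here the $h_j$ are the critical values, the $m_j$ are their indices, and $b_j\neq0$. The remainder gives a continuous function. The term $1/\lambda$ gives a jump, and the term $1/|\lambda|$ gives a logarithm.
\end{proof}

The next lemma is known, see \cite{V02,V15}. We include a proof for completeness.

\begin{lemma}\label{L:nash}
If $K$ is algebraically integrable then $M$ is real analytic. Each of its connected components lies in an irreducible algebraic hypersurface whose dual is a hypersurface.
\end{lemma}

\begin{proof}
By Remark \ref{R:sa}, the hyperplanes at which $V_K$ is not analytic lie in a proper algebraic set $\Sigma\subset\check\pp^n$. Let $M_0\subset M$ be the open set where the Gauss curvature is not zero. It meets every component of $M$. The tangent hyperplanes at the points of $M_0$ form an immersed real hypersurface, whose dual is $M_0$. By Lemma \ref{L:real} this hypersurface lies in $\Sigma$. Hence $M_0$ lies in a finite union of irreducible hypersurfaces $X_j=\{P_j=0\}$, whose duals are components of $\Sigma$ of codimension one.

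Let $p\in\overline{M_0}$, and write $M$ near $p$ as the graph of a function $f$. The smooth function $\prod_jP_j(y,f(y))$ vanishes on an open set accumulating at $p$, so its Taylor series at $p$ is zero. The Taylor series of $f$ is therefore a root of some $P_j$. Being algebraic it converges, and it parametrizes a branch of $X_j$. Since $\check X_j$ is a hypersurface, the Hessian determinant of this series is not zero.

Thus the Hessian determinant of $f$ has finite order at $p$, and at all nearby points. It follows that $M_0$ is dense near $p$. So $\overline{M_0}$ is open and closed, and it equals $M$. Now $M\subset\bigcup X_j$, and $M$ is analytic by Remark \ref{R:sa}. By analytic continuation each of its components lies in one $X_j$.
\end{proof}

\subsection{Real sections}
We now propagate the vanishing of $\delta$ to all real sections.

\begin{prop}\label{P:poly}
Suppose that $M=\partial K$ is connected and lies in an Archimedean hypersurface $X$. Then, for almost every $\xi$, we have $\partial_t^nA_K(\xi,t)=0$ away from the critical values of $u|_M$.
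\end{prop}

\begin{proof}
By Remark \ref{R:sa}, $M$ is analytic. At each point its complexification is a smooth branch of $X$. So $M$ lifts to the smooth locus of the normalization of $X$, and from there to $Z$.

Write $Z_s$ for the section defined by $u=s$. For almost every real $\xi$ the following holds: $\xi$ is regular, $(\xi,s)\in U$ for all but finitely many $s\in\C$, and every critical value of $u|_M$ gives a general point of $\check X$. Fix such a $\xi$.

For a non-critical $t\in\R$, orient $M_t=M\cap\{u=t\}$ as the boundary of $K\cap\{u=t\}$. By Stokes' theorem $A_K(\xi,t)=\pm\int_{M_t}\eta$. The function $u$ is a submersion on $Z$ near $M_t$, so $M_t$ deforms into cycles $M_s\subset Z_s^\circ$ for complex $s$ close to $t$. Call $t$ \emph{good} if $M_s$ is zero in $H_{n-2}(Z_s,\Q)$ for all $s\ne t$ close to $t$. By Lemma \ref{L:tube}, it suffices to show that every non-critical $t$ is good.

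Goodness is locally constant among non-critical values, because a punctured disc is connected. It holds below the minimum of $u|_M$, where $M_t$ is empty. Let $h$ be a critical value and suppose that $h-\varepsilon$ is good. Transport $M_{h-\varepsilon}$ along a half circle to a cycle $\gamma\subset Z_{h+\varepsilon}$. Its rational homology class is zero.

Let $\mathcal B$ be a Milnor ball around the critical point. By Lemma \ref{L:node}, outside $\mathcal B$ the family $Z_s$ is trivial over the disc $|s-h|\le\varepsilon$. Also outside $\mathcal B$, the real sections $M_t$ with $|t-h|\le\varepsilon$ move by an isotopy. Hence $\gamma$ and $M_{h+\varepsilon}$ have the same class relative to the Milnor fiber $Z_{h+\varepsilon}\cap\mathcal B$. Their difference comes from the homology of this fiber, so it is a multiple of $\delta$. As $X$ is Archimedean, $h+\varepsilon$ is good.
\end{proof}

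\subsection{Proofs of Theorem \ref{T:2} and Corollary \ref{C:1}}
For a compactly supported distribution $S$ on $\R$, let $\mathcal CS(s)=\langle S,(s-t)^{-1}\rangle$ be its Cauchy transform. It is rational exactly when $S$ has finite support, and then its poles form the support of $S$. For real $\xi\neq0$, integration by parts gives
\begin{equation}\label{E:Phi}
\Phi_K(\xi,\cdot)=\frac{(-1)^n}{n!}\,\mathcal C\big(\partial_t^nA_K(\xi,\cdot)\big).
\end{equation}
On the other hand, the moments $\mu_m(\xi)=\int_K(\xi\cdot x)^mdx$ are polynomials in $\xi$, and
\begin{equation}\label{E:series}
\Phi_K(\xi,s)=\sum_{m\ge0}\binom{n+m}{n}\mu_m(\xi)\,s^{-n-m-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:2}]
Let $K_j$ be the bodies bounded by the connected components $M_j$ of $M$. Then $\mathbf 1_K=\sum\pm\mathbf 1_{K_j}$ almost everywhere, so $A_K=\sum\pm A_{K_j}$.

Assume (a), and let $X_j\supset M_j$ be given by Lemma \ref{L:nash}. Take a general regular $\xi_0$, and let $h(\xi)$ be the minimum of $u$ on $M_j$. Near $(\xi_0,h(\xi_0))$ we have $A_{K_j}=\pm J\,\mathbf 1_{t>h}$, where $J$ is the vanishing period of $X_j$. The other $A_{K_i}$ are analytic there, since the hyperplane is transverse to $M_i$. So there is an analytic germ $E$ such that $A_K=E$ for $t<h$ and $A_K=E\pm J$ for $t>h$. Both germs are algebraic, hence so is $J$. This proves (b).

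Proposition \ref{P:poly}, applied to each $K_j$, shows that (b) implies (c).

Assume (c). By (\ref{E:Phi}), the series (\ref{E:series}) is rational in $s$ for almost every $\xi$. By Kronecker's criterion, the Hankel matrix of its coefficients then has finite rank. For some $r$ this rank is at most $r$ on a set of positive measure. The minors are polynomials in $\xi$, so the rank over $\R(\xi)$ is at most $r$. Kronecker's criterion over this field gives (d).

Assume (d). For general real $\xi$, formula (\ref{E:Phi}) shows that $\partial_t^nA_K$ is supported on the poles of $\Phi_K(\xi,\cdot)$, which are real. Suppose that $t$ is not a pole. Pairing $\partial^nA_K$ with the function $v\mapsto(v-t)^n\mathbf 1_{v\le t}$ and integrating by parts, we obtain
\[
V_K(\xi,t)=\sum_{h<t}\Res_{s=h}\ (s-t)^n\,\Phi_K(\xi,s)\,ds .
\]
Each residue is an algebraic function of $(\xi,t)$, and only finitely many sums of them can occur. So $V_K$ satisfies a polynomial equation on a dense set, and by continuity everywhere.
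\end{proof}

\begin{proof}[Proof of Corollary \ref{C:1}]
Let $\xi$ be general and let $h_1,\dots,h_r$ be the critical values of $u|_M$. By Proposition \ref{P:poly} no logarithm occurs in Lemma \ref{L:real}. Hence all the indices are even, and $r=\chi(M)$. The same lemma and (\ref{E:Phi}) show that the poles of $\Phi_K(\xi,\cdot)$ are exactly the $h_i$, each of order $k+1$.

Let $Q_0$ be the denominator of $\Phi_K$ in lowest terms. It is homogeneous, and $Q_0(0,1)\ne0$ because $\Phi_K$ is holomorphic at $(0,1)$. So all its irreducible factors can be taken monic in $s$. For general real $\xi$, the roots of each factor are among the $h_i$, and these are roots of the equation $Q$ of $\check X$. Hence every factor is proportional to $Q$, and after scaling
\[
Q(\xi,s)=\prod_{i=1}^r(s-h_i),\qquad\deg Q=r=\chi(M).
\]
If $\chi(M)=2$ then $\check X$ is a quadric. So is $X$, and its compact component $M$ is an ellipsoid. When $n=3$ we always have $2\le r=\chi(M)\le2$.
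\end{proof}

\section{Rigidity of convex bodies}

Let $K$ be as in Theorem \ref{T:3}, and let $h_-(\xi)$ and $h_+(\xi)$ be the minimum and the maximum of $\xi\cdot x$ on $K$. We will show that $h_\pm$ are the only roots of the equation of a suitable Legendre transform.

\subsection{Preliminaries}
By Remark \ref{R:sa}, $V_K$ is semialgebraic. Hence so are $h_\pm$ and $K$. Thus $\partial K$ lies in an algebraic hypersurface $X'$, and it is analytic outside an algebraic set $X''$ of dimension at most $n-2$.

If $\partial K$ is $C^1$, its Gauss map is semialgebraic and surjective, so it is a local diffeomorphism at some point outside $X''$. Under either hypothesis, then, $\partial K$ contains an analytic piece with non-zero curvature. We may assume that this piece lies in one irreducible component $X$ of $X'$. The dual of $X$ is a hypersurface, with irreducible equation $Q(\xi,t)$.

We need three standard facts about the analytic wave front set $WF_A$.
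\begin{enumerate}[(i)]
\item The indicator function of a semialgebraic set is a holonomic distribution \cite{Bernstein,Oaku}. So the characteristic variety of $\mathbf 1_K$ is the union of the conormal varieties of finitely many irreducible algebraic sets $Y_j\subset\C^n$.
\item $WF_A(\mathbf 1_K)$ lies in this characteristic variety \cite[Theorem 8.6.1]{Hormander}.
\item If $A_K(\xi,\cdot)$ is not analytic at $t$, then there is a point $x$ with $\xi\cdot x=t$ and $(x,\pm\xi)\in WF_A(\mathbf 1_K)$ \cite[\S8.5]{Hormander}.
\end{enumerate}

Fix a countable algebraically closed field $F\subset\C$ over which $X$, $X'$, $X''$, $Q$, the $Y_j$ and all the moments $\mu_m$ are defined. Call $\xi\in\C^n$ \emph{very general} if its coordinates are algebraically independent over $F$. Almost every $\xi$, real or complex, is very general. If $\xi$ is very general and $Q(\xi,h)=0$, then $(\xi,h)$ is a generic point of $\{Q=0\}$ over $F$. Any such point can be sent to any other by an automorphism of $\C$ fixing $F$.

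\subsection{Logarithms along the discriminant}
Put
\[
G(\xi,s)=\int_K\frac{dx}{s-\xi\cdot x}=\sum_{m\ge0}\mu_m(\xi)\,s^{-m-1}.
\]
For $\xi\in\C^n$ the series converges when $|s|>c|\xi|$, where $c=\max_K|x|$. For real $\xi$ it is the Cauchy transform of $A_K(\xi,\cdot)$. The logarithm of $G$ at one real point of $\check X$ forces a singularity at every generic point of $\check X$.

\begin{prop}\label{P:log}
Let $\xi\in\C^n$ be very general, and let $h$ be a root of $Q(\xi,\cdot)$. Then no analytic continuation of $G(\xi,\cdot)$ is holomorphic at $s=h$.
\end{prop}

\begin{proof}
Choose a very general real $\xi_0$ such that $\xi_0\cdot x$ attains its minimum $h_0$ on the curved piece of $\partial K$. Then $Q(\xi_0,h_0)=0$. Write $A_0=A_K(\xi_0,\cdot)$ and $G_0=\mathcal CA_0$.

Outside a finite set, $A_0$ is given by branches of finitely many algebraic functions. The span of all the branches of these functions is finite-dimensional and invariant under monodromy. So it is the full space of solutions of a linear differential operator $L$ with polynomial coefficients. The distribution $LA_0$ has finite support. The Cauchy transform commutes with derivation, and it commutes with multiplication by a polynomial up to the addition of a polynomial. Therefore
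\[
LG_0=R\quad\text{for some }R\in\C(s).
\]

We claim that the equation $Ly=R$ has no solution in $\C[[s-h_0]]$. Near $h_0$ we have $A_0=J_0\mathbf 1_{t>h_0}$, where $J_0$ is holomorphic and not zero, by (\ref{E:J}). Hence
\[
G_0=J_0(s)\log(s-h_0)+(\text{a holomorphic function}).
\]
If $y$ were a formal solution, then $G_0-y$ would be a solution of $L$ with a non-zero logarithmic term. But $L$ already has as many independent solutions in Puiseux series as its order. This is impossible in the differential field generated by the Puiseux series and $\log(s-h_0)$, whose field of constants is $\C$. The claim follows.

Let $\sigma$ be an automorphism of $\C$ over $F$ which sends $(\xi_0,h_0)$ to $(\xi,h)$. Let it act on the coefficients of series and of operators. The moments are defined over $F$, so $G_0^\sigma=G(\xi,\cdot)$ in $\C[[1/s]]$. Hence $G(\xi,\cdot)$ and all its continuations solve $L^\sigma y=R^\sigma$. By the claim, this equation has no solution in $\C[[s-h]]$.
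\end{proof}

\subsection{Proof of Theorem \ref{T:3}}
By Proposition \ref{P:log}, for very general $\xi\in\C^n$ all the roots of $Q(\xi,\cdot)$ satisfy $|h|\le c|\xi|$. Their elementary symmetric functions are thus locally bounded rational functions, that is, polynomials. Since $Q$ is irreducible, we may take it monic in $t$. Then $Q(\xi,\cdot)$ has exactly $\deg Q$ distinct roots.

Now let $\xi$ be real and very general, and let $h$ be one of these roots. The function $G(\xi,\cdot)$ is holomorphic off the real line, and it continues across every real point at which $A_K(\xi,\cdot)$ is analytic. By Proposition \ref{P:log}, $h$ is real and $A_K(\xi,\cdot)$ is not analytic at $h$.

Let $H=\{\xi\cdot x=h\}$. By (i)--(iii), there is a point $p\in\partial K\cap H$ such that $(p,\xi)$ belongs to the conormal variety of some $Y_j\ne\C^n$. So $H\in\check Y_j$. As $H$ is a generic point of $\check X$ over $F$, we get $\check Y_j=\check X$, and the closure of $Y_j$ is $X$.

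It follows that $p$ is the point where $H$ touches $X$, and this is a generic point of $X$ over $F$. In particular $p$ is a smooth point of $X'$ and does not lie on $X''$. So $\partial K$ is smooth at $p$, with tangent hyperplane $H$. By convexity $H$ supports $K$, that is,
\[
h\in\{h_-(\xi),h_+(\xi)\}.
\]

Consequently $\deg Q\le2$. The degree is not one, since $X$ is not a point. Hence $Q=(t-h_-)(t-h_+)$ for very general real $\xi$, and by continuity for all real $\xi$. Thus $h_+=\ell+\sqrt q$, with $\ell$ a linear form and $q$ a quadratic form. The form $q=(h_+-h_-)^2/4$ is positive definite, so $h_+$ is the support function of an ellipsoid. \qed

\section{Examples of algebraically integrable bodies}

We check condition (c) of Theorem \ref{T:2} by means of the following elementary fact. Let $f$ be a polynomial of degree $N$ on a ball of odd dimension $r$. The image of the measure $f\,dx$ under a non-zero linear form is supported on an interval, and its density there is a polynomial of degree at most $N+r-1$.

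\subsection{Tubes around adjoint orbits}
Let $\mathfrak g$ be the Lie algebra of a compact connected group, with an invariant scalar product. Let $\mathfrak t$ be a Cartan subalgebra, $r$ its dimension, $W$ the Weyl group, and $\varpi$ the product of the $N$ positive roots. Then $n=\dim\mathfrak g=2N+r$. We assume that $r$ is odd and $n\ge3$.

\begin{prop}
Let $O\subset\mathfrak g$ be an adjoint orbit. For small $\varepsilon>0$, the closed $\varepsilon$-neighborhood $K$ of $O$ is a smooth algebraically integrable body.
\end{prop}

\begin{proof}
The set $O\cap\mathfrak t$ is an orbit of $W$. A point of $O$ nearest to a regular $x\in\mathfrak t$ commutes with $x$, so it lies in $\mathfrak t$. Hence $K\cap\mathfrak t$ is the disjoint union of the balls of radius $\varepsilon$ centered on $O\cap\mathfrak t$.

Harish-Chandra's formula \cite{HC} says that, for a compactly supported invariant function $f$ on $\mathfrak g$, the restriction of $\varpi\hat f$ to $\mathfrak t$ is a constant multiple of the Fourier transform of $\varpi f|_{\mathfrak t}$. Apply it to $f=\mathbf 1_K$, along the line spanned by an element $\xi\in\mathfrak t$ with $\varpi(\xi)\neq0$. We find that $\partial_t^NA_K(\xi,\cdot)$ is proportional to the density of the image of $\varpi\,\mathbf 1_{K\cap\mathfrak t}\,dx$ under $\xi$. So $A_K(\xi,\cdot)$ is piecewise polynomial of degree at most $2N+r-1=n-1$. Almost every element of $\mathfrak g$ is conjugate to such a $\xi$.
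\end{proof}

The boundary of $K$ is a bundle of spheres of even dimension over $O$. Its Euler characteristic is $2\chi(O)$, which is twice the cardinality of $O\cap\mathfrak t$. For $\mathfrak g=\mathfrak u(r)$ we obtain the last three rows of Table \ref{Table:1}.

\subsection{Vassiliev's tubes}
Let $K=\{(|x|-1)^2+|y|^2\le\varepsilon^2\}\subset\R^{2a+1}\times\R^{2b}$, with $\varepsilon<1$. Let $f(v,y)$ be the indicator function of the two balls $(v\pm1)^2+|y|^2\le\varepsilon^2$ in $\R\times\R^{2b}$. The Bessel function of order $a-\frac12$ is elementary, and this gives
\[
\widehat{\mathbf 1_K}(\xi',\xi'')=\sum_{j=0}^{a-1}\beta_j\,|\xi'|^{-a-j}\ \widehat{v^{a-j}f}\,(|\xi'|,\xi'')
\]
for suitable constants $\beta_j$. Hence $A_K$ is piecewise polynomial of degree at most $(a+j)+(a-j)+2b=n-1$, and $K$ is algebraically integrable.

\section{Questions}

Theorem \ref{T:2} is a criterion. It does not provide a list of the non-convex examples in dimension five or more, and we do not know such a list. A first step would be the following.

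\begin{problem}
For fixed $n$, is the Euler characteristic of the connected boundary of a smooth algebraically integrable body bounded? For $n=5$, is it always $2$ or $4$?
\end{problem}

Theorem \ref{T:3} says nothing about convex bodies whose curvature vanishes almost everywhere. These include the polytopes, and the products of polytopes with ellipsoids of odd dimension.

\begin{problem}
Determine the convex algebraically integrable bodies of odd dimension which have no curved piece. Is their Fantappi\`e transform always rational?
\end{problem}

\begin{thebibliography}{99}

\bibitem{Agr} M. Agranovsky, \emph{On algebraically integrable bodies}, Contemp. Math. \textbf{733}, Amer. Math. Soc., 2019.

\bibitem{survey} M. Agranovsky, J. Boman, A. Koldobsky, V. Vassiliev and V. Yaskin, \emph{Algebraically integrable bodies and related properties of the Radon transform}, in Harmonic Analysis and Convexity, De Gruyter, 2023.

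\bibitem{Arnold} V. I. Arnold, \emph{Arnold's Problems}, Springer and PHASIS, 2004.

\bibitem{ABG} M. F. Atiyah, R. Bott and L. G{\aa}rding, \emph{Lacunas for hyperbolic differential operators with constant coefficients I}, Acta Math. \textbf{124} (1970), 109--189.

\bibitem{Bernstein} I. N. Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. \textbf{6} (1972), 273--285.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{Deligne} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem{HC} Harish-Chandra, \emph{Differential operators on a semisimple Lie algebra}, Amer. J. Math. \textbf{79} (1957), 87--120.

\bibitem{Hormander} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, second edition, Springer, 1990.

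\bibitem{KMY} A. Koldobsky, A. Merkurjev and V. Yaskin, \emph{On polynomially integrable convex bodies}, Adv. Math. \textbf{320} (2017), 876--886.

\bibitem{MP} D. Mar\'{\i}n and J. V. Pereira, \emph{Rigid flat webs on the projective plane}, Asian J. Math. \textbf{17} (2013), 163--191.

\bibitem{Oaku} T. Oaku, \emph{Algorithms for integrals of holonomic functions over domains defined by polynomial inequalities}, J. Symbolic Comput. \textbf{50} (2013), 1--27.

\bibitem{PRY} F. Pakovich, N. Roytvarf and Y. Yomdin, \emph{Cauchy-type integrals of algebraic functions}, Israel J. Math. \textbf{144} (2004), 221--291.

\bibitem{V02} V. A. Vassiliev, \emph{Applied Picard--Lefschetz Theory}, Math. Surveys Monogr. \textbf{97}, Amer. Math. Soc., 2002.

\bibitem{V15} V. A. Vassiliev, \emph{Newton's lemma XXVIII on integrable ovals in higher dimensions and reflection groups}, Bull. Lond. Math. Soc. \textbf{47} (2015), 290--300.

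\bibitem{V20} V. A. Vassiliev, \emph{Integrable bodies in odd-dimensional spaces}, preprint, 2020.

\end{thebibliography}

\end{document}
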